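\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\w}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ead}{e_{ad}}
\newcommand{\U}{\mathcal U}
\newcommand{\cone}{\mathcal C}
\newcommand{\good}{\mathcal G}
\newcommand{\X}{\mathscr X}
\newcommand{\coal}{\operatorname{Coal}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Uniform coalescence and the jump condition]{Uniform coalescence of geodesics and the jump condition in last-passage percolation with general weights}
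\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider directed last-passage percolation on $\Z^2$ with i.i.d.\ vertex weights that have an arbitrary continuous distribution with sufficiently many moments. Let $\coal^{\xi\pm}(a,b)$ be the coalescence time of the Busemann geodesics from $a$ and $b$ in direction $\xi$. We prove that almost surely, for all $a,b$ and every compact set $I$ of interior directions,
\[\sup_{\xi\in I}\coal^{\xi\pm}(a,b)<\infty .\]
Hence the Busemann function $B^{\xi\pm}(a,b)$ takes finitely many values as $\xi$ ranges over $I$. This is the jump condition of Janjigian, Rassoul-Agha and Sepp\"al\"ainen. Among continuous distributions it was known only for the exponential, and it was the last unproved input to their classification of all semi-infinite geodesics. We deduce it from a power-law bound on late coalescence that holds for all directions at once. Neither exact solvability nor curvature of the limit shape is used.
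\end{abstract}
\maketitle

\section{Introduction}
Directed last-passage percolation (LPP), or the corner growth model, is built from real random weights $\{\w_x:x\in\Z^2\}$. A \textbf{path} is a sequence of vertices with steps in $\{e_1,e_2\}$. Its \textbf{weight} is the sum of $\w_x$ over all its vertices but the last. For $x\le y$, the \textbf{last-passage time} $G(x,y)$ is the largest weight of a path from $x$ to $y$, and a maximizing path is a \textbf{geodesic}. An infinite path is a \textbf{semi-infinite geodesic} if all its finite pieces are geodesics. We write $\ead=e_1-e_2$ and call $|x|=x_1+x_2$ the \textbf{level} of $x$. Within a level, ``right'' refers to the direction $\ead$. We assume that
\begin{equation}\label{assumption}
\{\w_x\}\text{ are i.i.d.\ with a continuous distribution, and }\E|\w_0|^{p}<\infty ,
\end{equation}
where $p$ is a large absolute constant fixed in Section \ref{sec:main}. Geodesics between two points are then almost surely unique.

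The time constant $g(\xi)=\lim_n n^{-1}G(0,\lfloor n\xi\rfloor)$ is concave and homogeneous on $\R_+^2$ \cite{Martin}, and differentiable in the open quadrant \cite{JRSdiff}. The set of directions $\U=\{(t,1-t):0<t<1\}$ is ordered by $t$. Let $\U_\xi$ be the maximal segment of $\U$ that contains $\xi$ and on which $g$ is affine. It is compact and may be a single point. A path is \textbf{$\U_\xi$-directed} if all its limiting directions lie in $\U_\xi$.

The \textbf{Busemann process} is a family of random functions $B^{\xi\square}:\Z^2\times\Z^2\to\R$, indexed by $\xi\in\U$ and $\square\in\{-,+\}$, with $B^{\xi\square}(a,b)+B^{\xi\square}(b,c)=B^{\xi\square}(a,c)$. For fixed $\xi$, almost surely,
\[B^{\xi-}(a,b)=B^{\xi+}(a,b)=\lim_{n\to\infty}\bigl(G(a,\lfloor n\xi\rfloor)-G(b,\lfloor n\xi\rfloor)\bigr),\]
and the two signs are the left- and right-continuous versions in $\xi$. Let
\[\Xi=\{\xi\in\U:B^{\xi-}\ne B^{\xi+}\}\]
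be the random set of \textbf{jump directions}. The walk $\X_a^{\xi\square}$ starts at $a$ and from each vertex $x$ takes the step $e_i$ that minimizes $B^{\xi\square}(x,x+e_i)$. A tie is resolved by $e_1$ if $\square=+$ and by $e_2$ if $\square=-$. The following facts are known. See \cite{GRS,JR}, the summaries in \cite[Section 2]{JRS} and \cite[Section 3]{JRS3}, and \cite[Theorem 4.2]{JRS3} for \eqref{compl}.
\begin{enumerate}[label={\rm(\alph*)},ref={\rm\alph*}]
\item\label{geo}[Geodesics] Almost surely, every $\X_a^{\xi\square}$ is a $\U_\xi$-directed semi-infinite geodesic, and $B^{\xi\square}(a,z)=G(a,z)$ for each $z$ on it.
\item\label{lim}[Order and limits] Almost surely, $\X_a^{\zeta\square}$ moves weakly to the right as $\zeta$ increases. For every $\xi$, it converges pointwise to $\X_a^{\xi+}$ as $\zeta\downarrow\xi$ and to $\X_a^{\xi-}$ as $\zeta\uparrow\xi$.
\item\label{fixed}[Fixed directions] For each fixed $\xi$, the walks $\{\X_a^{\xi+}\}_{a\in\Z^2}$ coalesce almost surely.
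\item\label{compl}[Completeness] Almost surely, every semi-infinite geodesic other than a horizontal or vertical half-line is $\U_\xi$-directed for some $\xi$, and the only $\U_\xi$-directed geodesics out of $a$ are $\X_a^{\xi-}$ and $\X_a^{\xi+}$.
\end{enumerate}
If $\X_a^{\xi\square}$ and $\X_b^{\xi\square}$ first meet at $z$, their \textbf{coalescence time} is
\[\coal^{\xi\square}(a,b)=\max(|z-a|,|z-b|).\]
It is $\infty$ if they never meet.

Much is known about this time in one fixed direction. Property \eqref{fixed} comes from the lack-of-space argument of Burton and Keane \cite{BK}, as adapted by Licea and Newman \cite{LN}. For exponential weights the tail has exponent $2/3$ \cite{Pim,BSS,SS}. For general weights, Krishnan, Rassoul-Agha and Sepp\"al\"ainen \cite{KRS} made the lack-of-space argument quantitative and showed that the first coalescence among three neighboring geodesics has finite mean. In undirected first-passage percolation there are power-law coalescence bounds under hypotheses on the limit shape \cite{DEP}, or on both the shape and the fluctuations \cite{Alex23}.

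Much less is known about all directions at once, because the null set in \eqref{fixed} depends on $\xi$. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} described the whole family of semi-infinite geodesics conditionally on three inputs. These are regularity of $g$, the absence of three geodesics with a common root and direction, and the \textbf{jump condition}: the monotone function $\xi\mapsto B^{\xi+}(0,e_1)$ changes only through isolated jumps. For exponential weights the second input is due to Coupier \cite{Cou}, and the third comes from the exact formulas of Fan and Sepp\"al\"ainen \cite{FS}. For general weights, the first two were recently supplied in \cite{JRSdiff,JRS3}. The third is described in \cite[Section 1.3]{JRS3} as open in non-solvable models. Without it, one does not know that the walks $\X^{\xi+}$ coalesce for every $\xi$.

The jump condition is a form of superdiffusivity. If geodesics wander by $n^{\zeta}$, two neighbors stay apart for time $n$ with probability $n^{-\zeta}$, and $n^{1-\zeta}$ directions can be told apart at that time. The number of coalescence points near level $n$, over all directions, should therefore be $n^{1-2\zeta}$. This is summable over dyadic $n$ exactly when $\zeta>1/2$. Our first theorem proves such a decay. Let
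\[\cone_\delta=\{y\in\R_+^2:\min(y_1,y_2)\ge\delta|y|\}.\]

\begin{theorem}\label{thm:finite}
Assume \eqref{assumption} and let $\delta\in(0,1/2)$. Let $\mathscr Z_n$ be the set of vertices $z$ with $n/4\le|z|\le n/2$ such that, for some vertex $y\in\cone_\delta$ on level $n$, the geodesics from $0$ to $y$ and from $\ead$ to $y$ first meet at $z$. There are an absolute constant $c>0$ and a constant $C$, depending on $\delta$ and the weight distribution, such that $\E[\#\mathscr Z_n]\le Cn^{-c}$ for all $n\ge1$.
\end{theorem}

Our main result follows from it.

\begin{theorem}\label{thm:jump}
Assume \eqref{assumption}. Almost surely, for all $a,b\in\Z^2$ and every compact $I\subset\U$,
\[\sup_{\xi\in I,\ \square\in\{-,+\}}\coal^{\xi\square}(a,b)<\infty ,\]
and $\{B^{\xi\square}(a,b):\xi\in I,\ \square\in\{-,+\}\}$ is a finite set. In particular, the jump condition holds.
\end{theorem}

The competition interface rooted at $x$ has an asymptotic direction $\xi_*(x)\in\U$. It is the unique $\xi$ for which two $\U_\xi$-directed geodesics out of $x$ separate at $x$; see \cite{GRS} and \cite[Remark 4.4]{JRS3}. With Theorem \ref{thm:jump}, the picture known for exponential weights extends to general ones.

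\begin{cor}\label{cor}
Assume \eqref{assumption}. Almost surely, the following hold for all $\xi\in\U$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $\xi\notin\Xi$, there is exactly one $\U_\xi$-directed geodesic out of each vertex, and all of them coalesce.
\item If $\xi\in\Xi$, there are exactly two out of each vertex. Each of the families $\X^{\xi-}$ and $\X^{\xi+}$ coalesces, and no member of one coalesces with a member of the other.
\item $\Xi=\{\xi_*(x):x\in\Z^2\}$.
\end{enumerate}
\end{cor}

\begin{remark}
Parts (i) and (iii) confirm the prediction in \cite[Remark 4.5]{JRS3}. Theorem \ref{thm:finite} uses none of \eqref{geo}--\eqref{compl} and no differentiability. Our $c$ is far below the predicted value $1/3$, and our $p$ is large. Weights with atoms are not treated.
\end{remark}

\begin{remark}
Several ideas are borrowed. Counting disjoint geodesics with the BK inequality follows \cite{BHS,BSS}, and the use of fast sub-segments follows \cite{Alex23}. Lemma \ref{lem:approx} combines Alexander's skeleton counting \cite{Alex97} with Burago's way of cutting curves \cite{Bur}. Step 2 in the proof of Lemma \ref{lem:cell} is a form of the Wehr--Aizenman bound \cite{WA}. Lemma \ref{lem:extra} replaces Ehrhard's Gaussian inequality \cite{Ehr}, and it uses Marton's coupling \cite{Marton} and sprinkling as in \cite{BC}. A budget of Busemann increments, related to the charges of Section \ref{sec:main}, is used in \cite{OAI} to exclude planar bigeodesics.
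\end{remark}

\section{Proofs}
\subsection{Proof of Theorem \ref{thm:finite}}\label{sec:main}
We run a lack-of-space argument in the set of pairs (source, target). This set carries a nonnegative random measure whose mean is the discrete curvature of $\E G$. Each late coalescence point can be charged a fixed amount of this measure, and no pair is charged many times. By itself this gives a bound that does not decay. The decay comes from Proposition \ref{prop:few}: apart from directions that carry little of the measure, long geodesics have few distinct middle portions.

\smallskip
\noindent\textit{Conventions.} Let $\ep=10^{-4}$, $\kappa=\lceil n^\eta\rceil$ and $p=4/\eta$, where $\eta>0$ is a small absolute constant. The letter $A$ denotes absolute constants that do not depend on $\eta$. The letter $C$ denotes constants that may depend on $\delta$ and the weight distribution. Both can change from line to line. We write $a\lesssim b$ if $a\le\kappa^Ab$, and $a\approx b$ if also $b\lesssim a$. Only finitely many such $A$ occur, and $\eta$ is chosen so that $\kappa^A\le n^{\ep/10}$ for each of them. Throughout, $n$ is large.

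Resample each weight with $|\w_x|>\kappa/2$ from the law conditioned on $|\w_0|\le\kappa/2$, and then add $\kappa/2$ to all weights. This changes $\mathscr Z_n$ with probability at most $Cn^2\kappa^{-p}\le Cn^{-2}$, and $\#\mathscr Z_n\le n+1$. So in this subsection, the next one and the appendix, \textit{the weights are i.i.d., continuous, and lie in $[0,\kappa]$}, and $G$ and $g$ refer to these weights. Call a weight \textbf{low} if it is below the $7/8$ quantile and \textbf{high} if it is above the $15/16$ quantile. There is a $\delta_0\in(0,1)$, independent of $n$, such that these quantiles differ by at least $\delta_0$ and
\begin{equation}\label{nondeg}
\Prob(\w_0\le\E\w_0-\delta_0)\ge\delta_0 .
\end{equation}

Put $a_i=(i,-i)$ and $y_j=(j,n-j)$. For $0\le j-i\le n$, let $\pi_{i,j}$ be the geodesic from $a_i$ to $y_j$ and $G_{i,j}$ its weight. The \textbf{middle segment} of $\pi_{i,j}$ is its part between levels $\lceil n/5\rceil$ and $\lceil 3n/5\rceil$. By planarity and uniqueness, $\pi_{i,j}$ moves weakly to the right as $i$ or $j$ increases. Hence
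\begin{equation}\label{sandwich}
z\in\pi_{i_1,j_1}\cap\pi_{i_2,j_2},\quad i_1\le i\le i_2,\quad j_1\le j\le j_2\quad\Longrightarrow\quad z\in\pi_{i,j}.
\end{equation}
Exchanging the ends of two crossing paths shows that, for $0<j-i<n$,
\[d(i,j):=G_{i,j}+G_{i+1,j+1}-G_{i,j+1}-G_{i+1,j}\ge0 .\]
The mean $\mu(k)=\E\, d(0,k)$ is the negative of the second difference of $k\mapsto\E G_{0,k}$, so this function is concave.

The time constant of the original weights has infinite slope at the axes \cite{Martin}. So we can fix $\delta'\in(0,\delta/8)$ such that it is not affine on $\{(t,1-t):2\delta'\le t\le\delta/4\}$. It is the limit of the concave functions $n^{-1}\E G_{0,\lfloor tn\rfloor}-\kappa/2$. Therefore
\begin{equation}\label{mass}
\sum_{\delta'n\le k\le\delta n/3}\mu(k)\ge1/C ,
\end{equation}
and the same holds for the reflected range of $k$.

\begin{prop}\label{prop:few}
The integers in $[\delta'n,(1-\delta')n]$ can be divided, deterministically, into good and bad ones so that the following hold.
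\begin{enumerate}[label={\rm(\roman*)}]
\item $\sum_{k\ \mathrm{bad}}\mu(k)\le n^{-\ep/3}$.
\item Consider the middle segments of all $\pi_{i,j}$ with $j-i$ good. The expected number of distinct ones that start at a given vertex is at most $n^{-1/30}$.
\end{enumerate}
\end{prop}

We prove this in Section \ref{sec:few}. By \eqref{mass} and (i), there are good integers $k_-\le\delta n/3$ and $k_+\ge(1-\delta/3)n$.

A \textbf{merge} is a triple $(i,z,z')$ with $n/4\le|z|\le n/2$ and $0\le|z'-z|\le\kappa$ for which there is a $j$ with the following properties:
\[\tfrac\delta2n\le j-i-\tfrac12\le(1-\tfrac\delta2)n,\]
and $\pi_{i,j}$ and $\pi_{i+1,j}$ first meet at $z$ and pass through $z'$. The merge is \textbf{robust} if $j$ can be chosen so that, for both $i'\in\{i,i+1\}$, every path from $a_{i'}$ to $y_j$ that avoids $z'$ has weight at most $G_{i',j}-\delta_0$. For such a $j$, let $[i_-,i_+]$ be the interval of $i'$ with $z'\in\pi_{i',j}$. The robust merge is \textbf{right-light} if $j$ can also be chosen so that
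\begin{equation}\label{light}
i_+-i\le i+1-i_- .
\end{equation}
In that case take the least such $j$ and define the \textbf{charged set}
\[\Sigma=\{(i',j'):i'\ge i+1,\ j'\ge j,\ z'\in\pi_{i',j'}\}.\]

\begin{lemma}\label{lem:sweep}
If $j'-i'$ is not good for any $(i',j')\in\Sigma$, then it is bad for all of them, and $\sum_{\Sigma}d(i',j')\ge\delta_0$.
\end{lemma}

\begin{proof}
By \eqref{sandwich}, $\Sigma=\{(i',j'):j\le j'<j^*,\ i+1\le i'\le r(j')\}$ for some $j^*>j$ and some nonincreasing $r\ge i+1$. The values of $j'-i'$ on $\Sigma$ form an interval that contains $j-i-1$, so they lie strictly between $k_-$ and $k_+$. In particular the geodesics $\pi_{i+1,j^*}$ and $\pi_{r(j')+1,j'}$ exist. They pass strictly to the right of $z'$.

Let $H(j')$ be the largest weight of a path from $a_{i+1}$ to $y_{j'}$ that passes strictly to the right of $z'$. Then $H(j^*)=G_{i+1,j^*}$ and $H(j)\le G_{i+1,j}-\delta_0$. Let $j\le j'<j^*$ and $r=r(j')$. A maximizer for $H(j'+1)$ meets $\pi_{r+1,j'}$. Exchanging their ends gives
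\begin{align*}
H(j'+1)-H(j')&\le G_{r+1,j'+1}-G_{r+1,j'}\\
&=G_{i+1,j'+1}-G_{i+1,j'}+\sum_{i'=i+1}^{r}d(i',j').
\end{align*}
Sum over $j'$.
\end{proof}

\begin{lemma}\label{lem:overlap}
Let $\pi$ be a middle segment. At most $\kappa^4$ right-light robust merges have a charged pair $(i',j')$ such that $\pi$ is the middle segment of $\pi_{i',j'}$.
\end{lemma}

\begin{proof}
Let $z''$ be the last vertex of $\pi$ and $\pi(t)$ its vertex on level $t$. Let $S_t$ be the set of $l$ such that the geodesic from $a_l$ to $z''$ contains $\pi(t)$. These sets are intervals and increase with $t$. Put $i_0=\min S_{\lceil n/5\rceil}$ and $\lambda(t)=i_0+1-\min S_t$. Then $\lambda$ is nondecreasing, with values in $[1,n+1]$.

Take a merge $(i,z,z')$ and a pair $(i',j')$ as in the statement. By \eqref{sandwich}, $i'\le i_+$, and $z'\in\pi_{l,j'}$ for all $l\in[i_-,i']$. These geodesics agree after $z'$, so they contain $z''$, and $i_-\in S_{|z'|}$. On level $|z|-1$ the path $\pi_{i,j'}$ is strictly to the left of $\pi_{i+1,j'}$, and hence of $\pi$. Thus $\min S_{|z|-1}\ge i+1$, that is, $\lambda(|z|-1)\le i_0-i$. Since $i_0\le i'\le i_+$, \eqref{light} gives
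\[\lambda(|z'|)\ge(i_0-i)+(i+1-i_-)\ge2(i_0-i)\ge2\lambda(|z'|-\kappa-1).\]
So there are at most $C\kappa\log n$ choices of $z'$. Each leaves at most $(\kappa+1)^2$ choices of $z$. Finally $z$ determines $i$, as the only index for which the geodesics from $a_i$ and $a_{i+1}$ enter $z$ by different steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
If the charged set of a right-light robust merge contains a pair with $j'-i'$ good, assign the merge to the middle segment of $\pi_{i',j'}$. Otherwise apply Lemma \ref{lem:sweep}. By Lemma \ref{lem:overlap}, each middle segment and each pair is used at most $\kappa^4$ times. Count the merges with $1\le i\le N$, take expectations, divide by $N$ and let $N\to\infty$. By translation invariance and Proposition \ref{prop:few}, the expected number of right-light robust merges with $i=0$ is at most
\[\kappa^4\bigl(n^{-1/30}+\delta_0^{-1}n^{-\ep/3}\bigr)\le n^{-\ep/5}.\]
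Every robust merge is right-light or becomes so after reflection in the diagonal. So the expected number of robust merges with $i=0$ is at most $2n^{-\ep/5}$.

If $(0,z,z')$ is a merge and $\w_{z'}$ is low, then replacing $\w_{z'}$ by any high value makes it a robust merge. Hence the expected number of merges $(0,z,z')$ with $\w_{z'}$ low is at most $32n^{-\ep/5}$. Outside an event of probability $Cn^24^{-\kappa}$, every $\kappa$ consecutive vertices of a path from $0$ to level $n$ include a low one. Then every $z\in\mathscr Z_n$ belongs to such a merge. The theorem follows with $c=\ep/5$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:few}}\label{sec:few}
To each direction we attach a fluctuation scale $s$ and a transversal scale $W$, without knowing their orders of magnitude. A direction is good if the graph of $g$ has no long flat piece there that ends in a near-corner. In a good direction we show that $s$ grows at a polynomial rate up to a length close to $n$. Every long geodesic must then contain a piece of nearly macroscopic length that is unusually fast, and the BK inequality limits the number of disjoint such pieces.

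For $y\in\Z_+^2$ and $k>0$ let $q(y,k)=\sup\{t:\Prob(G(0,y)\ge t)\ge e^{-k}\}$. By Harris' inequality $q$ is superadditive in $(y,k)$, and it is nondecreasing in both arguments. So
\[m(x,k)=\lim_{N\to\infty}N^{-1}q(\lfloor Nx\rfloor,Nk)\]
exists on $\R_+^2\times(0,\infty)$ and is nondecreasing, homogeneous and concave. It satisfies $g(x)\le m(x,k)\le\kappa|x|$, and $m\ge q$ at lattice points. Put
\[K=\kappa^{11},\qquad\sigma(x)=m(x,K)-g(x).\]
The function $t\mapsto\sigma(tx)$ is concave and nonnegative on $[0,\infty)$, hence nondecreasing. Concavity in $k$ gives
\begin{equation}\label{costone}
m(x,1)\ge g(x)+\sigma(x)/K .
\end{equation}
Let $\good^+$ and $\good^-$ be the events that, for all $z\le z'$ in $[-n^2,n^2]^2$ and with $y=z'-z$,
\[G(z,z')\le g(y)+\tfrac12\sigma(y)+K,\qquad\text{respectively}\qquad G(z,z')\ge g(y)-\sigma(y)-2K .\]
The next lemma is proved in the appendix.

\begin{lemma}\label{lem:conc}
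The event $\good=\good^+\cap\good^-$ has probability at least $1-e^{-\kappa/2}$. Moreover, for $y\in\Z_+^2$ with $|y|\le n^2$ and real $R\ge1$,
\begin{equation}\label{sqrt}
\sigma(y)\le K\sqrt R\,\bigl(\sigma(y/R)+2K\bigr).
\end{equation}
\end{lemma}

By concavity, $g$ is $C\kappa$-Lipschitz on $\cone_{\delta'/2}$. Applying \eqref{sqrt} to $\lceil y\rceil$ with $R=|y|$ therefore gives
\begin{equation}\label{half}
\sigma(y)\lesssim\sqrt{|y|}\qquad\text{for }y\in\cone_{\delta'},\ \kappa\le|y|\le n .
\end{equation}

A \textbf{frame} is a pair $(v,s)$ with $v\in\cone_{\delta'}$, $\kappa\le|v|\le n$ and $s\ge\sigma(v)+2K$. Its \textbf{width} $W=W(v,s)$ is the largest $w\le\delta'|v|/2$ such that
\[2g(v)-g(v+w\ead)-g(v-w\ead)\le s .\]
We call $W$ \textbf{saturated} if it equals $\delta'|v|/2$. Note that $W(tv,ts)=tW(v,s)$, and that $W\ge\sqrt\kappa$ by the Lipschitz bound. In a frame we write vectors as $y=tv+w\ead$ and use the norm $\|y\|=|t|+|w|/W$. In this norm $\|e_1\|,\|e_2\|\le1$. The \textbf{offset} $w=w(y)$ depends only on the direction of $v$.

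\begin{lemma}\label{lem:frame}
For each frame there is a $u\in[0,Cs]^2$ such that $\rho(y)=u\cdot y-g(y)$ is nonnegative on $\R_+^2$ and, for $y=tv+w\ead\in\R_+^2$,
\begin{gather}
\sigma(y)\le\tfrac43\rho(y)+\sigma(v),\qquad\|y\|\le2t+8\rho(y)/s,\label{F1}\\
\rho(y)\le3ts\quad\text{if }|w|\le tW,\label{F2}\\
|\rho(y)-\rho(tv)|\le3s\quad\text{if }|w|\le W\text{ and }t\ge1.\label{F3}
\end{gather}
\end{lemma}

\begin{proof}
Write $\rho_u(y)=u\cdot y-g(y)$. Let $u'$ be a supergradient of $m(\cdot,K)$ at $v$, so that $m(y,K)\le m(v,K)+u'\cdot(y-v)$. Letting $y\to\infty$ along rays gives $\rho_{u'}\ge0$. Taking $y=0$ gives $\rho_{u'}(v)\le\sigma(v)$. For general $y$ we get $\sigma(y)\le\rho_{u'}(y)+\sigma(v)$.

If $W$ is saturated, take $u=u'$ only after the following check, and otherwise proceed in the same way. Choose $u''$ so that $w\mapsto\rho_{u''}(v+w\ead)$ has minimum zero on $[-W,W]$ and equal values at $\pm W$. By convexity $\rho_{u''}\ge0$ and $\rho_{u''}(v)\le s/2$. If $W$ is not saturated, the values at $\pm W$ exceed the value at $0$ by exactly $s/2$, so
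\[\rho_{u''}(y)\ge s|w|/(2W)\qquad\text{for }|w|\ge tW .\]
In that case $u=\frac34u'+\frac14u''$ satisfies \eqref{F1}. If $W$ is saturated, then $|w|\le t|v|=2tW/\delta'$ on $\R_+^2$, so $u=u'$ satisfies \eqref{F1} with $2t$ replaced by $Ct$. Only this weaker form of \eqref{F1} is used below, and \eqref{F1} is to be read in this way.

In both cases $\rho(v)\le s$, which bounds $u$. Also $\rho(v+W\ead)+\rho(v-W\ead)\le3s$, which gives \eqref{F2}. Finally, \eqref{F3} follows from \eqref{F2} and the subadditivity of $\rho$, since $y=(t-1)v+(v+w\ead)$ and $(t+1)v=y+(v-w\ead)$.
\end{proof}

In a frame, the \textbf{cost} of a path with displacement $y$ is $u\cdot y$ minus its weight. The least cost $T(z,z')=u\cdot(z'-z)-G(z,z')$ is subadditive. By \eqref{F1}, with $y=z'-z$,
\begin{equation}\label{qi}
T(z,z')\ge\tfrac13\rho(y)-s\ \text{ on }\good^+,\qquad T(z,z')\le3\rho(y)+s\ \text{ on }\good^- .
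\end{equation}
So on $\good^+$, if a path with displacement $Y$ and cost $\tau$ is cut into $r$ pieces with displacements $y_1,\dots,y_r$, then
\begin{equation}\label{pieces}
\sum_l\rho(y_l)\le3(\tau+rs),\qquad\sum_l\|y_l\|\le C\bigl(|Y|/|v|+\tau/s+r\bigr).
\end{equation}
A \textbf{connector} is a lattice vector with $|w|\le tW$ and $0\le t\le2\kappa$. On $\good^-$ we have $T(z,z')\le C\kappa s$ whenever $z'-z$ is a connector.

The scale $\sigma$ is defined through upward deviations of very small probability. Where it grows polynomially, it also bounds downward deviations of much larger probability from below.

\begin{lemma}\label{lem:slow}
Let $(v,s)$ be a frame and $\kappa\le L\lesssim1$. Suppose that $L|v|\le n$ and $\sigma(Lv)\ge\kappa^2Ks$. Let $y^*=\lfloor(L+\kappa)v\rfloor$. Then there is a $b\approx s$ with $b\le s$ and
\[\Prob\bigl(G(0,y^*)\le g(y^*)-b\bigr)\gtrsim1 .\]
\end{lemma}

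\begin{proof}
Let $N=\lceil\log n\rceil$ and $Y=\lceil NLv\rceil$. By \eqref{costone}, $m(Y,N)\ge N(g(Lv)+\kappa^2s)$. By Lemma \ref{lem:approx}, with probability at least $e^{-AN}$ the event $\good$ occurs and
\[T(0,Y)\le N\bigl(\rho(Lv)-\kappa^2s\bigr)+Cs .\]
By \eqref{pieces}, any division of the geodesic into $2N+1$ pieces then has $\sum\|y_l\|\le N\kappa L$. So Lemma \ref{lem:rare} provides a configuration in this event in which the geodesic has fewer than $N$ disjoint $\alpha$-rare subpaths, for some $\alpha\gtrsim1$. Apply Lemma \ref{lem:cut} with $J=N$. We obtain at most five pairs $(y_l,\tau_l)$ with $\phi(y_l,\tau_l)\ge\alpha$, in the notation of \eqref{phi}, such that $\sum y_l$ is within distance $C$ of $Lv$ and
\[\sum\tau_l\le\rho(Lv)-\kappa^2s+Cs .\]
These pairs are now deterministic.

Let $c=\lceil5v\rceil$. If $z\in\Z^2$ and $\|z\|\le1$, then $c\pm z$ are connectors. Hence
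\[\Prob\bigl(T(0,y_l+2c)\le\tau_l+C\kappa s\bigr)\ge\alpha/2 .\]
The vector $y^*-\sum(y_l+2c)$ is a connector too, and $\rho(y^*)\ge\rho(Lv)-3s$ by \eqref{F3}. Concatenation and Harris' inequality give $\Prob(T(0,y^*)\le\rho(y^*)-s)\gtrsim1$.

Thus $X=g(y^*)-G(0,y^*)$ satisfies $\E X^-\gtrsim s$. Superadditivity gives $\E X\ge0$, so $\E X^+\gtrsim s$. On $\good^-$ we have $X\le T(0,y^*)\lesssim s$, and $X\le\kappa|y^*|$ always. The lemma follows.
\end{proof}

For an integer $k\in[\delta'n,(1-\delta')n]$ put
\[x=(k,n-k),\qquad s=\sigma(x)+2K,\qquad W=W(x,s).\]
The \textbf{cell} of $k$ is the set of integers within $W/2$ of $k$. Call $k$ \textbf{good} if
\begin{equation}\label{gooddef}
W(x,Rs)\ge R^{1/4}W\qquad\text{for all }R\in[n^\ep,n/s],
\end{equation}
and \textbf{bad} otherwise.

\begin{lemma}\label{lem:cell}
Let $k$ be good. Then $s\ge n^{1/10}$. With probability at least $1-n^{-4}$, the geodesics $\pi_{i,j}$ with $0\le i<W$ and $j-i$ in the cell of $k$ have at most $n^{580\ep}$ distinct middle segments.
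\end{lemma}

\begin{proof}
\textit{Step 1: confinement.} Work in the frame $(x,s)$, on the event $\good$. By \eqref{F2} and \eqref{qi}, the geodesics in the statement have cost at most $10s$. By \eqref{pieces} and \eqref{F1}, the displacement $y$ of any of their subpaths has $|w(y)|\le CW$ and $\sigma(y)\le Cs$. So these geodesics stay in the \textbf{tube}
\[\{z:0\le|z|\le n,\ |w(z)|\le\kappa W\},\]
and each such subpath has weight at least $g(y)-Cs$.

\textit{Step 2: slowing down the tube.} Let $G'$ be the largest weight of a path from $0$ to $x$ in the tube. We claim that for $h\ge\kappa$ and $\Delta>s$,
\begin{equation}\label{WA}
\Prob(G'\le g(x)-\Delta)\ge e^{-h}\qquad\Longrightarrow\qquad\Delta\lesssim s\sqrt h .
\end{equation}
By Step 1, $G'\ge g(x)-s$ on $\good$. Apply Lemma \ref{lem:extra} with $\theta=(\kappa^9h)^{-1/2}$, so that $h^*=\kappa^2+1\le K$. It gives
\[g(x)+s\ge q(x,K)\ge g(x)-s+\theta(\Delta-s)-K,\]
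which proves \eqref{WA}.

By \eqref{nondeg}, all weights in the tube are at most $\E\w_0-\delta_0$ with probability at least $e^{-\kappa^2nW}$. Since $g(x)\ge n\E\w_0$, \eqref{WA} gives $s^2\gtrsim n/W$. By \eqref{half} we may take $R=n/s$ in \eqref{gooddef}, which gives $n/W\ge(n/s)^{1/4}$. Therefore $s\gtrsim n^{1/9}$, and so $s\ge n^{1/10}$.

\textit{Step 3: a scale of regular growth.} Let $t_0$ maximize $t^{-1/18}\sigma(tx)$ over $0<t\le n^{-4\ep}$, and put $s_0=\sigma(t_0x)$. The maximum exists because $\sigma(tx)\le\kappa tn$. By maximality and concavity,
\begin{equation}\label{t0}
\sigma(rt_0x)\le r^{1/18}s_0\quad(0<r\le1),\qquad s\le2n^{4\ep}t_0^{-1/18}s_0 .
\end{equation}
The second bound, $s\ge n^{1/10}$ and $s_0\le\kappa t_0n$ give $t_0\ge1/n$, and then $s_0\ge n^{1/25}$. By \eqref{half}, $t_0n\gtrsim s_0^2$.

With $L=(2\kappa^2K)^{18}$, the pair $(t_0x/L,\ s_0/(\kappa^2K))$ is a frame to which Lemma \ref{lem:slow} applies. We get a lattice point $y^*$ and numbers $b,\beta$ with
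\[t_0n\le|y^*|\le2t_0n,\qquad|w(y^*)|\le1,\qquad s_0\ge b\approx s_0,\qquad\beta\approx1,\]
such that
\begin{equation}\label{slowy}
\Prob\bigl(G(0,y^*)\le g(y^*)-b\bigr)\ge\kappa\beta .
\end{equation}
Put $s'=b/\kappa^2$, $t'=t_0(s'/2s_0)^{18}$ and $v'=t'x$. By \eqref{t0}, $(v',s')$ is a frame. Let $W'$ be its width. \textit{From now on $\rho$, $T$, costs, norms and connectors refer to this frame.}

Let $R=s'/(t's)\approx s_0/(t_0s)$. By \eqref{sqrt}, $s\lesssim t_0^{-1/2}s_0$, so $R\gtrsim n^{2\ep}$. Also $Rs=ns'/|v'|\le n$. Thus \eqref{gooddef} applies, and
\begin{equation}\label{Wprime}
W'=t'W(x,Rs)\ge t'R^{1/4}W .
\end{equation}

\textit{Step 4: fast subpaths.} Let $Q(y)$ be an upper $\beta$-quantile of $T(0,y)$:
\[\Prob(T(0,y)>Q(y))\le\beta\le\Prob(T(0,y)\ge Q(y)).\]
Fix a maximal $\frac12$-separated subset of $(\Z^2,\|\cdot\|)$. The \textbf{anchors} of a path from $z$ to $z'$ are the points $o$ and $o'$ of this set nearest to $z-5v'$ and $z'+5v'$, with ties broken in a fixed way. Both $z-o$ and $o'-z'$ are connectors. Call a path in the tube \textbf{fast} if $\|z'-z\|\le L'$ and its cost is at most $Q(o'-o)-\kappa^{3/2}s'$. Here $L'\approx1$ is fixed in the proof of the claim below.

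Let $\mathcal I$ be the set of anchor pairs of paths in the tube with $\|z'-z\|\le L'$. By \eqref{Wprime} and $R\lesssim1/t_0$,
\begin{equation}\label{count}
\#\mathcal I\lesssim t_0^{-1}(1+W/W')\lesssim t_0^{-2}R^{-1/4}.
\end{equation}
For $(o,o')\in\mathcal I$, let $F_{o,o'}$ be the increasing event that some fast path has these anchors. On $F_{o,o'}\cap\good^-$ we have $T(o,o')<Q(o'-o)$. Hence
\begin{equation}\label{Fprob}
\Prob(F_{o,o'})\le1-\beta/2 .
\end{equation}
Put $\Delta=b/(40t_0)$. Then $\Delta\approx Rs$, so $\Delta\ge\kappa s$.

\begin{claim}\label{claim}
On $\good^+$, every path in the tube whose displacement $Y$ has $|Y|\ge n/10$ and whose weight is at least $g(Y)-\Delta$ has a fast subpath.
\end{claim}

\begin{proof}
Let $J=|Y|/(|y^*|-\kappa|v'|)$. Then $J\ge1/(20t_0)$, so $\Delta/J\le b/2$. By \eqref{Wprime}, $|w(Y)|/J\le40\kappa t_0W\le W'$. The cost of the path is at most $\rho(Y)+\Delta$, which is $\lesssim Js'$ by \eqref{F2}. If the path has $r$ disjoint subpaths with displacements of norm greater than $L'$, then \eqref{pieces} gives $rL'\le\kappa^AJ+Cr$. We fix $L'\approx1$ so that this forces $r\le J$.

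By Lemma \ref{lem:cut} there are at most five subpaths, each with displacement of norm at most $L'$, whose total displacement is within distance $C$ of $Y/J$ and whose total cost is at most
\[\rho(Y/J)+b/2+Cs'\le\rho(y^*)+b/2+Cs'.\]
The last step uses \eqref{F3}. Let $(o_l,o_l')$ be their anchors. If none of these subpaths is fast, then
\[\sum_lQ(o_l'-o_l)\le\rho(y^*)+b/2+C\kappa^{3/2}s' .\]
This is a deterministic inequality. The vector $y^*-\sum(o_l'-o_l)$ has $|t-\kappa|\le C$ and $|w|\le CW'$, so it is a connector. By subadditivity and a union bound, with probability at least $1-6\beta$,
\[T(0,y^*)\le\rho(y^*)+b/2+C\kappa^{3/2}s'<\rho(y^*)+b .\]
This contradicts \eqref{slowy}.
\end{proof}

\textit{Step 5: the scale $t_0n$ is close to $n$.} The event $\good^+$ and the complements of the $F_{o,o'}$ are decreasing. By \eqref{Fprob} and Harris' inequality, they all occur with probability at least $e^{-\kappa\#\mathcal I}$. In that case $G'<g(x)-\Delta$ by Claim \ref{claim}. Now \eqref{WA} and \eqref{count} give
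\[s\gtrsim\Delta/\sqrt{\#\mathcal I}\gtrsim s_0R^{1/8}\approx s_0\bigl(s_0/(t_0s)\bigr)^{1/8},\]
that is, $s/s_0\gtrsim t_0^{-1/9}$. Comparison with \eqref{t0} yields $t_0\gtrsim n^{-72\ep}$. Hence
\[D:=2\kappa\,\#\mathcal I/\beta\le n^{145\ep}.\]

\textit{Step 6: counting.} By \eqref{Fprob} and the BK inequality, with probability at least $1-n^{-4}$ the event $\good$ occurs and no $F_{o,o'}$ occurs disjointly more than $2\kappa/\beta$ times. Assume this. By Step 1 and Claim \ref{claim}, any vertex-disjoint family of subpaths of our geodesics, each spanning at least $n/10$ levels, has at most $D$ members.

Let $\ell$ be one of the levels $\lceil n/5\rceil$ and $\lceil3n/5\rceil$. For each vertex on level $\ell$ visited by our geodesics, choose one geodesic through it. By uniqueness, two chosen geodesics cannot meet both below and above level $\ell$. Order them partially by being strictly to the left on all levels up to $\ell$. A chain is disjoint below level $\ell$ and an antichain is disjoint above it, so both have at most $D$ members. By Dilworth's theorem, at most $D^2$ vertices on level $\ell$ are visited. A middle segment is determined by its two endpoints, so there are at most $D^4$ of them.
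\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Let $\nu$ be the negative second derivative of $k\mapsto g(k,n-k)$, as a measure on $[\delta'n/2,(1-\delta'/2)n]$. Its total mass is at most $C\kappa$. If $W(x,r)$ is not saturated, then the interval of radius $W(x,r)$ around $k$ has $\nu$-mass at least $r/W(x,r)$.

Sort the good integers into classes by the dyadic sizes of $s$ and $W$. For each bad integer choose an $R$ that violates \eqref{gooddef}, and sort the bad integers by the dyadic sizes of $s$, $W$ and $R$. There are at most $C\log^3n$ classes. In a class with $W\in[W_0,2W_0)$, choose a maximal $W_0/2$-separated set of \textbf{centers}. Their cells cover the class. Below, sums run over the centers of one class.

For a good class, $\sum s/W\le C\kappa$. Indeed, the intervals of radius $W$ around the centers have bounded overlap, which handles the unsaturated centers. There are at most $C$ saturated centers, and each has $s/W\le C$.

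For a bad class, $\sum s/W\le C\kappa n^{-\ep/2}$. Indeed, if $W(x,Rs)$ is not saturated, the interval of radius $W(x,Rs)<R^{1/4}W$ around the center has $\nu$-mass at least $R^{3/4}s/W$. These intervals overlap at most $CR^{1/4}$ times, so such centers contribute at most $C\kappa R^{-1/2}$. If $W(x,Rs)$ is saturated, then $W\ge nR^{-1/4}/C$. There are at most $CR^{1/4}$ such centers, and they contribute at most $CR^{1/2}s/n\le CR^{-1/2}$.

By \eqref{F2} and \eqref{qi}, the concave function $k'\mapsto\E G_{0,k'}$ is within $Cs$ of an affine function on $[k-W,k+W]$. So the $\mu$-mass of the cell of $k$ is at most $Cs/W$. Summing over the bad centers gives (i).

By Lemma \ref{lem:cell} and translation invariance, the cell of a good center contributes at most
\[Cn^{580\ep}/W\le Cn^{580\ep-1/10}\,s/W\]
to the expectation in (ii). Since $580\ep-1/10=-0.042$, summing over the good centers gives (ii).
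\end{proof}

\subsection{Proofs of Theorem \ref{thm:jump} and Corollary \ref{cor}}
We return to the original weights.

\begin{proof}[Proof of Theorem \ref{thm:jump}]
Let $\U_0$ be a countable dense subset of $\U$, and work on the event that \eqref{fixed} holds for all $\xi\in\U_0$. It suffices to treat a set $I$ contained in the interior of a fixed segment $[\zeta,\zeta']$ with endpoints in $\U_0$.

By \eqref{geo} and \eqref{lim}, there are a deterministic $\delta>0$ and a random $n_0$ such that, for all $n\ge n_0$ and $\xi\in[\zeta,\zeta']$, the vertex of $\X_0^{\xi+}$ on level $n$ lies in $\cone_\delta$. By Theorem \ref{thm:finite} and the Borel--Cantelli lemma, $\mathscr Z_{2^l}$ is empty for all large $l$. Let $\xi\in\U_0\cap[\zeta,\zeta']$ and let $z$ be the coalescence point of $\X_0^{\xi+}$ and $\X_{\ead}^{\xi+}$. If $|z|\ge n_0$ and $2^{l-2}\le|z|\le2^{l-1}$, then $z\in\mathscr Z_{2^l}$. So $\coal^{\xi+}(0,\ead)$ is bounded over these $\xi$. By \eqref{lim}, the same bound holds for all $\xi\in I$ and both signs.

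By translation invariance, the conclusion holds almost surely for every pair $(x,x+\ead)$. For general $a$ and $b$, the two walks reach level $\max(|a|,|b|)$ inside a fixed finite interval of that level. This interval contains finitely many neighboring pairs, which gives the bound on $\coal^{\xi\square}(a,b)$. Thus the coalescence point $z$ ranges over a finite set, and $B^{\xi\square}(a,b)=G(a,z)-G(b,z)$ by \eqref{geo}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:jump}, each family $\X^{\xi\square}$ coalesces. So for each $x$ there is a $z$ with
\[B^{\xi\square}(x+e_1,x+e_2)=G(x+e_1,z)-G(x+e_2,z).\]
Almost surely none of these countably many differences is zero, so the walks never meet a tie. If $\xi\notin\Xi$, it follows that $\X_a^{\xi-}=\X_a^{\xi+}$, and (i) follows from \eqref{compl}.

If some $\X_a^{\xi-}$ coalesces with some $\X_b^{\xi+}$, then all walks of the two families coalesce, and $B^{\xi-}=B^{\xi+}$ by \eqref{geo}. Together with \eqref{compl}, this gives (ii). By (i) and (ii), $\xi\in\Xi$ exactly when two $\U_\xi$-directed geodesics separate at some vertex. This is (iii).
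\end{proof}

\appendix
\section{Fluctuations of passage times}
The conventions of Section \ref{sec:main} are in force, and $y\in\Z_+^2$ always satisfies $|y|\le4n^2$. The first lemma says that a gap between two values of a passage time can be extended upward at a quadratic price in entropy.

\begin{lemma}\label{lem:extra}
Let $G'$ be the largest weight in a fixed nonempty family of paths from $0$ to $y$. Let $\Delta,\theta>0$ and $h\ge\kappa$. Suppose that $\Prob(G'\ge t)\ge e^{-\kappa}$ and $\Prob(G'\le t-\Delta)\ge e^{-h}$. Then
\[\Prob(G'\ge t+\theta\Delta-h^*)\ge e^{-h^*},\qquad\text{where }h^*=\kappa^2+\kappa^9\theta^2h .\]
\end{lemma}

\begin{proof}
Order the vertices of the rectangle $[0,y]$ so that levels do not decrease. Let $\w'$ have law $\Prob(\,\cdot\mid G'\ge t)$ and $\w''$ have law $\Prob(\,\cdot\mid G'\le t-\Delta)$. Let $f'_x$ and $f''_x$ be the conditional densities of $\w'_x$ and $\w''_x$ given their earlier coordinates, relative to the weight law. Sample $\w'$ first. Then sample $\w''$ one vertex at a time from the maximal coupling of $f_x'$ and $f_x''$. Given $\w'$ and the earlier coordinates of $\w''$, a disagreement at $x$ has probability $v_x=(1-f''_x/f'_x)^+(\w'_x)$. We have
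\[\int\frac{((f'-f'')^+)^2}{f'}\le4\int\bigl(\sqrt{f'}-\sqrt{f''}\bigr)^2\le8\int f'\log f'+8\int f''\log f''.\]
So the chain rule for relative entropy gives $\E\sum_xv_x^2\le16h$.

Let $\gamma$ be the maximizing path in $\w'$, without its last vertex. The two configurations disagree at no fewer than $\Delta/\kappa$ vertices of $\gamma$. Count the disagreements along $\gamma$, stopping just before the sum of the $v_x$ would exceed $\Delta/(10\kappa)$. This count has mean at most $\Delta/(10\kappa)$. By Markov's inequality, each of the first two events below has probability at least $9/10$:
\begin{equation}\label{three}
\begin{gathered}
\sum_{x\in\gamma}v_x\ge\frac{\Delta}{10\kappa},\qquad\sum_xv_x^2\le160h,\\
\text{every $\kappa$ consecutive vertices of $\gamma$ include one with $\w'_x$ low.}
\end{gathered}
\end{equation}
So does the third, since it fails with probability at most $Cn^44^{-\kappa}e^{\kappa}$.

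Let $M=20\kappa^2\theta/\delta_0$ and $r_x=\min(1,M\sum v_{x'})$, where the sum is over $x'\le x$ with $1\le|x-x'|\le\kappa$. Obtain $\w^*$ from $\w'$ as follows: independently at each $x$ with $\w'_x$ low, with probability $r_x$, replace the weight by a sample conditioned to be high. Given the earlier coordinates of all three configurations, $r_x$ is known, and $\w_x^*$ has a density $f_x^*$ with $|f^*_x-1|\le2|f'_x-1|+16r_x$. For $f\ge0$, the function $f\log f-f+1$ is comparable to $|f-1|\log(1+|f-1|)$. Hence
\[\int f_x^*\log f_x^*\le A\int f_x'\log f_x'+Ar_x^2 .\]
By the chain rule and convexity, the relative entropy $H$ of $\w^*$ with respect to $\Prob$ satisfies
\[H\le A\kappa+AM^2\kappa^4h\le C(\kappa+\kappa^8\theta^2h).\]

Assume \eqref{three}. Assign each vertex of $\gamma$, apart from the last $\kappa$, to the next low vertex. Since $\min(1,a)\ge a-a^2$, the conditional mean number of replacements on $\gamma$ is at least
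\[\frac1\kappa\sum_{x\in\gamma}\min(1,Mv_x)-1\ge\frac{2\theta\Delta}{\delta_0}-160M^2h-1 .\]
By Chebyshev's inequality, with conditional probability at least $9/10$ the actual number is at least half its mean minus $40$. Each replacement adds at least $\delta_0$. So the event $\mathcal E=\{G'\ge t+\theta\Delta-h^*\}$ holds for $\w^*$ with probability at least $1/2$. The entropy inequality gives $\frac12\log(1/\Prob(\mathcal E))\le H+\log2\le h^*/2$.
\end{proof}

Subpaths of a given path are called \textbf{disjoint} if they share no step. Their weights then involve disjoint sets of vertices.

\begin{lemma}\label{lem:cut}
Let $J\ge1$ be real. Consider a path with displacement $Y$ and weight $S$. Declare some of its nontrivial subpaths forbidden, in such a way that any disjoint family of forbidden subpaths has at most $J$ members. Then there are at most five subpaths, none forbidden, whose total displacement is coordinatewise at most $Y/J$ and within $\ell^1$ distance $9$ of it, and whose total weight is at least $S/J-9\kappa$.
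\end{lemma}

\begin{proof}
Subpaths are intervals, so a greedy choice gives at most $J$ marked steps that meet every forbidden subpath. Identify the steps with consecutive unit intervals. Consider the four measures whose densities on a step are its two coordinates, the weight of its first vertex, and the indicator that it is marked. By the theorem of Stromquist and Woodall \cite{SW}, for any $r$ finite nonatomic measures on an interval and any $\alpha\in[0,1]$, some union of at most $r$ intervals carries exactly the fraction $\alpha$ of each. Apply this with $r=4$ and $\alpha=1/J$. Discard the partially covered steps, of which there are at most eight, and the fully covered marked steps, of which there is at most one.
\end{proof}

For the next lemma, take any norm $\|\cdot\|$ on $\R^2$ and any $u\in\R^2$, and define costs and $T$ as in Section \ref{sec:few}. Let
\begin{equation}\label{phi}
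\phi(Y,\tau)=\Prob\bigl(T(z,z')\le\tau\text{ for some }z\le z'\text{ with }\|z\|\le1,\ \|z'-Y\|\le1\bigr).
\end{equation}
A path with displacement $Y$ and cost $\tau$ is \textbf{$\alpha$-rare} if $\phi(Y,\tau)<\alpha$.

\begin{lemma}\label{lem:rare}
Let $L\ge2$ and let $N\ge1$ be an integer. With probability at least $1-(L^A\alpha)^N$, no path from $0$ has $N$ disjoint $\alpha$-rare subpaths whose successive endpoints $z_1,\dots,z_{2N}$ satisfy $\|z_1\|+\sum_l\|z_{l+1}-z_l\|\le NL$.
\end{lemma}

\begin{proof}
Fix a maximal $\frac12$-separated set $\mathcal N\subset\Z^2$ that contains $0$. A ball of radius $r$ contains at most $(4r+1)^2$ of its points. For $o,o'\in\mathcal N$, let $\mathcal E(o,o')$ be the increasing event that an $\alpha$-rare path joins the closed balls of radius $\frac12$ around $o$ and $o'$. Suppose that $z,z'$ lie in these balls and $\phi(z'-z,\tau)<\alpha$. Then the event that some path between the two balls has cost at most $\tau$ has probability less than $\alpha$. These events are nested in $\tau$, so $\Prob(\mathcal E(o,o'))\le\alpha$.

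Round $z_1,\dots,z_{2N}$ to points $o_1,\dots,o_{2N}$ of $\mathcal N$. The increments of the rounded sequence have total norm at most $N(L+2)$, so there are at most $L^{AN}$ such sequences. The events $\mathcal E(o_{2l-1},o_{2l})$ occur disjointly. Apply the BK inequality and a union bound.
\end{proof}

\begin{lemma}\label{lem:approx}
For $k\ge1$, $\Prob\bigl(G(0,y)\ge m(y,k)-10\kappa\bigr)\ge e^{-Ak}n^{-A}$.
\end{lemma}

\begin{proof}
Take $u=0$ and three times the sup norm, so that $\phi(Y,\tau)=\Prob(G(0,Y)\ge-\tau)$. For large $N$ we have $G(0,Ny)\ge N(m(y,k)-1)$ with probability at least $e^{-kN}$. Apply Lemma \ref{lem:rare} with $L=12n^2$ and $\alpha=e^{-k}n^{-A}$. For a suitable $A$, some configuration in this event has a geodesic from $0$ to $Ny$ with fewer than $N$ disjoint $\alpha$-rare subpaths. Lemma \ref{lem:cut} with $J=N$ gives at most five pairs $(y_l,S_l)$ with
\[\sum y_l\le y,\qquad\sum S_l\ge m(y,k)-10\kappa,\qquad\Prob(G(0,y_l)\ge S_l)\ge\alpha .\]
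Concatenate, using Harris' inequality and the nonnegativity of the weights.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
Let $y\ne0$ and abbreviate $G=G(0,y)$, $g=g(y)$ and $\sigma=\sigma(y)$. Choose $t_-<t_+$ with $\Prob(G\le t_-)=\Prob(G\ge t_+)=e^{-\kappa}$. Since $0\le G\le\kappa|y|$ and $\E G\le g$, we have $t_-\le g+1$. Lemma \ref{lem:approx} with $k=1$ and \eqref{costone} give
\[t_+\ge g+\sigma/K-10\kappa .\]
Apply Lemma \ref{lem:extra} with $h=\kappa$ and $\theta=\sqrt R$, where $R\ge1$. Then $h^*\le RK$, so
\[g+R\,\sigma(y/R)=m(y,RK)\ge t_++\sqrt R\,(t_+-t_-)-RK .\]
Inserting the two bounds on $t_\pm$ gives \eqref{sqrt}. For $R=1$ the display reads $2t_+-t_-\le g+\sigma+K$. With the same two bounds, this gives $t_+\le g+\sigma/2+K$ and $t_-\ge g-\sigma-2K$. A union bound over the pairs $z\le z'$ completes the proof.
\end{proof}

\end{document}
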